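\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\newcommand{\rr}{\mathbb{R}}
\newcommand{\rn}{\rr^N}
\newcommand{\rz}{\rr^{2N}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\pl}{\partial}
\newcommand{\gm}{\boldsymbol\gamma}
\newcommand{\be}{\beta}
\newcommand{\sig}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\z}{\zeta}
\newcommand{\vp}{\varphi}
\newcommand{\varep}{\varepsilon}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\noi}{\noindent}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
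\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title[Nonlocal kinetic Harnack estimates]{Harnack estimates for nonlocal kinetic equations\\ in the whole phase space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Harnack's inequality is known to be false for local solutions to nonlocal kinetic equations. We prove that it is true, without a waiting time, for every non-negative solution in the whole phase space. The coefficients are merely measurable, and neither growth nor periodicity is imposed on the solution. The inequality follows from two further results: sharp two-sided bounds for the fundamental solution, and a representation of all non-negative solutions by their initial traces.
\end{abstract}

\maketitle

\section{Introduction}
Let $s\in(0,1)$ and let $I\subset\rr$ be an open interval. We study the nonlocal kinetic equation
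\begin{equation}\label{Eq:1}
\pl_t u+v\cdot\nabla_x u+{\rm p.v.}\int_{\rn}a(t,x,v,w)\frac{u(t,x,v)-u(t,x,w)}{|v-w|^{N+2s}}\,\d w=0
\quad\text{in }I\times\rn\times\rn .
\end{equation}
The coefficient $a$ is measurable in $\rr\times\rr^{3N}$ and symmetric in $(v,w)$, and $0<C_o\le a\le C_1$. We call $\{s,N,C_o,C_1\}$ the data. Weak solutions are defined in \S~\ref{S:notion}. In the phase variable $z=(x,v)$, this is a drift-diffusion equation with the divergence-free drift $(v,0)$, whose diffusion acts in only half of the variables. It is the basic linear model for the Boltzmann equation without cut-off, cf.~\cite{IS}.

When the diffusion acts in all variables, Harnack's inequality is due to Kassmann \& Weidner \cite{KW} in the absence of a drift, and to Liao \cite{Liao} for divergence-free drifts; see also \cite{NNSW,CZ}. Liao points to lower bounds for fundamental solutions and to initial traces as the next goals. He also asks whether a drift is compatible with the discovery of \cite{LW} that \emph{global} solutions need no waiting time; see \cite{Prasad,CDS} for related nonlinear results.

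For the kinetic drift, Harnack's inequality itself is in question. It holds for second order kinetic equations \cite{GIMV}. For \eqref{Eq:1}, Imbert \& Silvestre \cite{IS} proved a weak Harnack estimate and H\"older regularity; see also \cite{Stokols,Loher1}. However, Kassmann \& Weidner \cite{KW-fail} showed that Harnack's inequality fails for local solutions, even if $a\equiv1$. The substitutes known to us are nonlinear in the solution \cite{Loher1}, carry an additional tail term \cite{APP}, or put further hypotheses on the solution \cite{Loher2}. We show that the classical inequality is restored, in a stronger form, as soon as the equation holds in the whole phase space.

Throughout the paper,
\[
\be:=N+2s,\qquad D:=N\Big(1+\frac1s\Big),\qquad \br{\,\cdot\,}:=1+|\cdot|.
\]

\subsection{Bounds for the fundamental solution}
For $z=(x,v)$, $z'=(x',v')$ and $\theta=t-\tau>0$, define
\begin{align*}
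G(t,z;\tau,z'):={}&\theta^{-D}\Big(1+\frac{|v-v'|}{\theta^{\frac1{2s}}}+\frac{|x-x'-\theta v'|}{\theta^{1+\frac1{2s}}}\Big)^{-\be}\\
&\times\int_0^1\Big(1+\frac{|x-x'-\theta(\sig v'+(1-\sig)v)|}{\theta^{1+\frac1{2s}}}\Big)^{-\be}\d\sig .
\end{align*}

\begin{theorem}\label{Thm:kernel}
There is a continuous function $\Gamma(t,z;\tau,z')$, defined for $t>\tau$, such that the finite energy solution to \eqref{Eq:1} with datum $g_o\in L^2(\rz)$ at time $\tau$ is $\int\Gamma(t,z;\tau,z')g_o(z')\,\d z'$. Moreover,
\[
\gm^{-1}G\le\Gamma\le\gm\, G
\]
for a constant $\gm>1$ depending only on the data.
\end{theorem}

\noi This is the counterpart for \eqref{Eq:1} of the bounds of Aronson \cite{Aronson} and of Chen \& Kumagai \cite{CK}. For constant $a$, sharp bounds were found by Hou \& Zhang \cite{HZ}, and by Grube \cite{Grube} if $N=1$; up to constants, $G$ is the profile in \cite{HZ}. For measurable coefficients, fundamental solutions are constructed in \cite{AIN2}, and non-matching upper and lower bounds appear in \cite{Loher2}. We know of no earlier matching bounds in that case.

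\subsection{Harnack's estimates}
For $z_o=(x_o,v_o)$, let $Q_\rho(t_o,z_o)$ be the kinetic cylinder
\[
\big\{t_o-\rho^{2s}<t\le t_o,\quad |x-x_o-(t-t_o)v_o|<\rho^{1+2s},\quad |v-v_o|<\rho\big\}.
\]
Our main result is the following.

\begin{theorem}\label{Thm:Harnack}
Let $u\ge0$ be a global weak solution to \eqref{Eq:1}. Then $u$ has a continuous representative. There exists $\gm>1$ depending only on the data, such that
\[
u(t_1,z_1)\le\gm\, u(t_2,z_2)\qquad\text{for all }(t_1,z_1),\,(t_2,z_2)\in Q_\rho(t_o,z_o)\text{ with }t_1\le t_2,
\]
provided that $[t_o-2\rho^{2s},t_o]\subset I$.
\end{theorem}

\noi The choice $t_1=t_2$ is allowed, so the estimate is of elliptic type. Nothing is assumed about $u$ at infinity beyond the convergence of the integral in \eqref{Eq:1}. In particular, the theorem covers solutions that are periodic in $x$.

The next result identifies the size of $u$ with a kinetic tail. We state it in dimensionless form; it corresponds to the last Harnack estimate of \cite[\S~1.3]{Liao} with the time gap removed.

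\begin{theorem}\label{Thm:tail}
Let $u\ge0$ be a global weak solution to \eqref{Eq:1}, and let $[0,1]\subset I$. There exists $\gm>1$ depending only on the data, such that
\[
\gm^{-1}\sup_{|z|\le1}u(1,z)\le\int_0^1\int_{\rz}\frac{u(t,z)}{\br{x}^{\be}\br{z}^{\be}}\,\d z\d t\le\gm\inf_{|z|\le1}u(1,z).
\]
\end{theorem}

The hypotheses of Theorem~\ref{Thm:Harnack} are sharp in the following sense.

\begin{proposition}\label{Prop:sharp}
Let $a$ be any coefficient as above.
\begin{itemize}
\item[(i)] There are global solutions $u_j>0$ in $I=(-3,1)$ with $u_j(0,0)/u_j(-\frac34,0)\to\infty$.
\item[(ii)] Let $N\ge2$ and $t_*>0$, and let $\Omega$ be either $\{|x|<1\}\times\rn$ or $\rn\times\{|v|<1\}$. There are bounded weak solutions $u_j\ge0$ in $\rr\times\Omega$ with $u_j(0,0)/u_j(t_*,0)\to\infty$.
\end{itemize}
\end{proposition}

\noi By (i), the order $t_1\le t_2$ cannot be dropped, in contrast with the drift-free theory of \cite{LW}. By (ii), when $N\ge2$ the equation has to hold for all positions and for all velocities, even if a waiting time is granted.

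\subsection{Initial traces}
Non-negative global solutions can be described completely.

\begin{theorem}\label{Thm:trace}
Let $I=(0,T)$ with $T\le\infty$. The formula
\begin{equation}\label{Eq:Widder}
u(t,z)=\int_{\rz}\Gamma(t,z;0,z')\,\d\mu(z')
\end{equation}
is a bijection between the non-negative global weak solutions to \eqref{Eq:1} and the non-negative Radon measures $\mu$ satisfying
\begin{equation}\label{Eq:adm}
\int_0^\theta\int_{\rz}\frac{\d\mu(z)\,\d\sig}{\br{z}^{\be}\br{x+\sig v}^{\be}}<\infty\qquad\text{for all }\theta\in(0,T).
\end{equation}
Moreover, $u(t,\cdot)\to\mu$ in the sense of distributions as $t\downarrow0$.
\end{theorem}

\noi For parabolic equations, such results go back to Widder \cite{Widder} and Aronson \cite{Aronson}, and to \cite{BPSV} for the fractional heat equation. The following Liouville property has no second order analogue, as $e^{t+v_1}$ shows.

\begin{corollary}\label{Cor:Liouville}
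A global weak solution to \eqref{Eq:1} in $I=(-\infty,T)$ that is bounded from one side is constant.
\end{corollary}

\subsection{Technical innovation}
A long jump changes the velocity but not the position. Hence the tail acts as a source that can concentrate in $x$, and the local $L^1$--$L^\infty$ estimate on which \cite{KW,Liao,LW} rest is not available. Our proofs do not use such an estimate.

We pass to the frame that moves with the free transport, and separate long jumps from short ones. This separation is Meyer's \cite{Meyer}, and its use for heat kernels follows \cite{BGK}. The key point is that the short range evolution preserves every slowly varying weight, both forward and backward in time (Lemma~\ref{Lm:weights}). It can therefore be moved past any number of long jumps at the price of a constant per jump. Smoothing is then needed on just one of the intervals between jumps, and we pick the longest. What remains is a convolution inequality in which the coefficient no longer appears.

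To represent an arbitrary solution $u\ge0$, we compare it with the potentials of its level sets. This yields polynomial growth in $L^q$ for some $q>1$, which replaces the missing local bound. The only results on regularity that we import are the two theorems of \cite{IS} recalled in Proposition~\ref{Prop:IS}. The symmetry and the pointwise bounds of the kernel are used throughout, so the Boltzmann kernel itself is not covered.

\subsection{Definitions and notation}\label{S:notion}
\subsubsection{Notion of solution}
Let $Y:=\pl_t+v\cdot\nabla_x$. Denote by $\cL$ the integral operator in \eqref{Eq:1}, and by
\[
\cE(u,\vp):=\iiint a\,\frac{\big(u(x,v)-u(x,w)\big)\big(\vp(x,v)-\vp(x,w)\big)}{2|v-w|^{\be}}\,\d w\d v\d x
\]
its bilinear form at a given time.

\begin{definition}
Let $E,E'\subset\rn$ be open. A measurable function $u$ on $I\times E\times\rn$ is a weak solution in $I\times E\times E'$ if
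\[
u\in C\big(I;L^2_{\loc}(E\times E')\big)\cap L^2_{\loc}\big(I\times E;W^{s,2}_{\loc}(E')\big),\qquad
\int_{\rn}\frac{|u|}{\br{v}^\be}\,\d v\in L^1_{\loc}(I\times E),
\]
and $\int_I\cE(u,\vp)\,\d t=\iint u\,Y\vp\,\d z\d t$ for all $\vp\in C_o^\infty(I\times E\times E')$. It is global if $E=E'=\rn$.
\end{definition}

A function $g$ has \emph{finite energy} on $[\tau,T]$ if it belongs to $C([\tau,T];L^2(\rz))$ and to $L^2((\tau,T)\times\rn;W^{s,2}(\rn))$, and if $Yg\in L^2((\tau,T)\times\rn;W^{-s,2}(\rn))$.

\subsubsection{Notation}
We write $K_\rho(\cdot)$ for balls in $\rn$ or $\rz$ and omit the center if it is the origin. The letter $\gm$ stands for varying constants that depend only on the data, and $f\approx g$ means $\gm^{-1}g\le f\le\gm g$.

The class of equations \eqref{Eq:1} with given data is invariant under time translations, the Galilean maps $(t,x+x_o+tv_o,v+v_o)$, and the dilations $(\lambda^{2s}t,\lambda^{1+2s}x,\lambda v)$. The map $(-t,-x,v)$ turns the backward equation $-Yu+\cL u=0$ into one of this class. Hence every estimate below has a backward version with the same proof.

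\subsection{Organization}
Section~\ref{S:energy} contains the energy estimates, and Section~\ref{S:prep} the properties of the propagators. Theorem~\ref{Thm:kernel} is proven in Section~\ref{S:kernel}, and the representation formula in Section~\ref{S:rep}. The remaining results are derived in Section~\ref{S:Harnack}.

\section{Energy estimates}\label{S:energy}

\subsection{The moving frame}
In Sections~\ref{S:energy}--\ref{S:rep}, unless we refer to the \emph{original variables}, time ranges over $[0,1]$ or a subinterval, and $u(t,x,v)$ is replaced by $u(t,x+tv,v)$. This change preserves Lebesgue measure and distorts distances by at most a factor $2$. It turns $Y$ into $\pl_t$ and Galilean maps into translations. A jump $h$ of the velocity at time $t$ becomes a jump of $z$ by
\[
\ell_th:=(-th,h).
\]
Thus \eqref{Eq:1} reads $\pl_tu+\cL u=0$, where
\[
\cL u(z)={\rm p.v.}\int_{\rn}\big(u(z)-u(z+\ell_th)\big)k(t,z,h)\,\d h,\qquad k:=\frac{a(t,x+tv,v,v+h)}{|h|^{\be}} .
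\]
Let $\nu_t$ be the image of $\br{h}^{-\be}\d h$ under $\ell_t$. It is a finite, even measure on $\rz$.

We split $\cL$ in two ways. First, let $\cL_o$ and $\cE_o$ be the parts of $\cL$ and $\cE$ with $|h|\le1$. Then
\begin{equation}\label{Eq:split1}
\cL=\cL_o+\kappa-J,\qquad J_tf(z):=\int_{|h|>1}f(z+\ell_th)\,k\,\d h,\qquad \kappa:=J_t1 .
\end{equation}
The operator $J_t$ is symmetric and bounded on $L^2$, and $J_tf\le\gm\,\nu_t*f$ for $f\ge0$. Second,
\begin{equation}\label{Eq:split2}
\cL=\cL'+c_*-M,\qquad M_tf:=\tfrac12C_o\,\nu_t*f,\qquad c_*:=M_t1 .
\end{equation}
Here $c_*$ is a constant, and $\cL'$ is an operator of our class whose coefficient lies in $[\frac12C_o,C_1]$.

Let $\cV$ consist of the functions that, in the original variables, belong to $C([0,1];L^2_{\loc})$ and to $L^2_{\loc}([0,1]\times\rn;W^{s,2}_{\loc})$. If $[0,1]\subset I$, a global solution $u$ lies in $\cV$, and $Ju,\,Mu\in L^1_{\loc}$.

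\subsection{Estimates with an integrable source}
\begin{proposition}\label{Prop:energy}
Let $u\in\cV$ satisfy $\pl_tu+\cL_ou=F$, where $F\in L^1_{\loc}([0,1]\times\rz)$ and one of $F_\pm$ is in $L^2_{\loc}$. Then $F(1+u_+)\in L^1_{\loc}$. Suppose that either $q=2$, or $q\in(1,2)$ and $u\ge0$. Then for $t_1<t_2$ and $0\le\z\in C^\infty_o(\rz)$,
\begin{equation}\label{Eq:energy}
\int u_+^q\z^2\,\d z\Big|_{t_1}^{t_2}\le\frac{\gm}{q-1}\int_{t_1}^{t_2}\!\!\int u_+^q\sup_{K_2(z)}|\nabla\z|^2\,\d z\d t+q\int_{t_1}^{t_2}\!\!\int Fu_+^{q-1}\z^2\,\d z\d t .
\end{equation}
If $q=2$, one may add $\int_{t_1}^{t_2}\cE_o(\z u_+,\z u_+)\,\d t$ to the left-hand side.
\end{proposition}
\begin{proof}
Let $\psi=\Psi'\ge0$ be Lipschitz. We claim that
\begin{equation}\label{Eq:chain}
\int\Psi(u)\z^2\,\d z\Big|_{t_1}^{t_2}+\int_{t_1}^{t_2}\cE_o\big(u,\psi(u)\z^2\big)\,\d t=\int_{t_1}^{t_2}\!\!\int F\psi(u)\z^2\,\d z\d t .
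\end{equation}
Assume first that $\psi$ is bounded, and work in the original variables, where $Y\z=0$. Mollification in $(t,x)$ commutes with $Y$, so $Yu_\varep=F_\varep-(\cL_ou)_\varep$. Test this with $\psi(u_\varep)\z^2$ times a cutoff in time. Locally, $F_\varep\to F$ in $L^1$ and $(\cL_ou)_\varep\to\cL_ou$ in $L^2_{t,x}W^{-s,2}_v$. Along a subsequence, the test functions converge boundedly a.e.\ and weakly in $L^2_{t,x}W^{s,2}_v$. This gives \eqref{Eq:chain}, after the time cutoff is removed by continuity in $L^2_{\loc}$.

For general $\psi$, apply this to $\min\{\psi,j\}$. As $j\to\infty$, the left-hand side converges to a finite limit, since $u\in\cV$. On the right, the contributions of $F_\pm$ are monotone and one of them is bounded. Hence both are bounded, and \eqref{Eq:chain} follows. The choice $\psi(r)=r_+$ gives the first assertion.

Denote by the indices $1,2$ the values at $z$ and $z+\ell_th$. For $q=2$, take $\psi(r)=r_+$ and use
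\[
(u_1-u_2)(u_{1+}\z_1^2-u_{2+}\z_2^2)\ge(u_{1+}\z_1-u_{2+}\z_2)^2-u_{1+}u_{2+}(\z_1-\z_2)^2 .
\]
For $q<2$, take $\psi(r)=(r_++\varep)^{q-1}$ and use, for $A\ge B>0$,
\[
(A-B)(A^{q-1}\z_1^2-B^{q-1}\z_2^2)\ge-\frac{A^q}{q-1}(\z_1-\z_2)^2 .
\]
This is clear if $\z_1\ge\z_2$. Otherwise, by concavity, the left-hand side is at least $A^{q-2}[(q-1)X^2-2AX(\z_2-\z_1)]$ with $X=(A-B)\z_2$, and we minimize in $X$. Since $k$ is symmetric, $|\ell_th|\le2|h|$ and $\int_{|h|\le1}|h|^{2-\be}\d h<\infty$, we obtain \eqref{Eq:energy}, upon letting $\varep\to0$ if $q<2$.
\end{proof}

\subsection{The Cauchy problem}
Let $\mathcal A$ be $\cL$ or $\cL_o+\kappa$. For $g_o\in L^2(\rz)$ and $H\in L^2((\tau,T)\times\rz)$, the problem
\begin{equation}\label{Eq:Cauchy}
\pl_tg+\mathcal Ag=H,\qquad g(\tau)=g_o
\end{equation}
has a unique finite energy solution, and the product rule for $\frac{\d}{\d t}\int g_1g_2\,\d z$ holds for finite energy functions. This is the standard outcome of J.-L.~Lions' method and the above mollification; see \cite{AIN}.

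We write $S(t,\tau)$ for the propagator of $\cL$, $S'(t,\tau)$ for that of $\cL'$, and $P(t,\tau)$ for that of $\cL_o+\kappa$. By the product rule they are contractions in $L^2$, their adjoints solve the backward problems, and Duhamel's formula holds.

\begin{lemma}\label{Lm:comp}
Let $0\le u\in\cV$ satisfy $\pl_tu+\mathcal Au=F$ with $0\le F\in L^1_{\loc}$, and assume $Ju\in L^1_{\loc}$ if $\mathcal A=\cL$. Let $g$ solve \eqref{Eq:Cauchy}. If $g_o\le u(\tau)$ and $H\le F$ on $\{g>u\}$, then $g\le u$.
\end{lemma}
\begin{proof}
Let $\mathcal A=\cL$; in the other case omit $J$. The difference $f=g-u$ satisfies
\[
\pl_tf+\cL_of=-\kappa f+Jf+H-F .
\]
The right-hand side is at most $\kappa|f|+|Jg|+|H|\in L^2_{\loc}$, and at most $Jf_+$ where $f>0$. Moreover $f_+\le|g|\in L^2$. Use \eqref{Eq:energy} with $q=2$ and cutoff functions $\z\uparrow1$ whose gradients tend to zero uniformly. We get $\|f_+(t)\|_2^2\le\gm\int_\tau^t\|f_+\|_2^2$, and so $f_+=0$.
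\end{proof}

Taking $u=0$ and $u=1$, we see that the propagators and their adjoints preserve positivity and are contractions in $L^\infty$, and hence in $L^1$. We extend them to non-negative measurable functions by monotone convergence. Iterating Duhamel's formula for \eqref{Eq:split1} gives $S=\sum_{n\ge0}S_n$, where $S_0=P$ and
\begin{equation}\label{Eq:Dyson}
S_n(t,\tau)=\int_{\tau<t_1<\dots<t_n<t}P(t,t_n)J_{t_n}P(t_n,t_{n-1})\cdots J_{t_1}P(t_1,\tau)\,\d t_1\cdots\d t_n .
\end{equation}
In particular $P\le S$. The splitting \eqref{Eq:split2} gives a similar series of positive operators. Keeping only the term with two jumps, we find
\begin{equation}\label{Eq:two}
S(1,0)\ge e^{-c_*}\int_{0<t_1<t_2<1}S'(1,t_2)M_{t_2}S'(t_2,t_1)M_{t_1}S'(t_1,0)\,\d t_1\d t_2 .
\end{equation}

\section{Preparatory materials}\label{S:prep}

\subsection{Two known estimates}
The following are special cases of \cite[Theorems~1.5 \& 1.6]{IS}. The hypotheses made there on the kernel hold by the symmetry and the bounds of $a$.

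\begin{proposition}\label{Prop:IS}
There exist $\alpha,\varep,r_o\in(0,1)$ depending only on the data, such that the following holds in the original variables for all $g$ of finite energy on $[-1,0]$.
\begin{itemize}
\item[(i)] If $g$ is bounded and $Yg+\cL g=F$ in $(-1,0]\times K_1\times K_1$ with $F$ bounded, then
\[
\|g\|_{C^\alpha((-\frac12,0]\times K_{1/2}\times K_{1/2})}\le\gm\big(\|g\|_\infty+\|F\|_\infty\big).
\]
\item[(ii)] If $g\ge0$ solves \eqref{Eq:1} and $B:=K_{r_o^{1+2s}}\times K_{r_o}$, then
\[
\Big(\int_{-1}^{-1+r_o^{2s}}\!\!\int_Bg^\varep\,\d z\d t\Big)^{\frac1\varep}\le\gm\operatorname*{ess\,inf}_{(-r_o^{2s},0]\times B}g .
\]
\end{itemize}
\end{proposition}

\subsection{A Nash-type lemma}
The next proof combines Nash's argument \cite{Nash} with a splitting of frequencies in the spirit of Bouchut \cite{Bouchut}.

\begin{lemma}\label{Lm:Nash}
For all $t>\tau$ we have $\|S(t,\tau)\|_{L^1\to L^\infty}\le\gm(t-\tau)^{-D}$.
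\end{lemma}
\begin{proof}
By invariance, take $\tau=0$ and $t\le1$. Let $g=S(\cdot,0)g_o$ with $g_o\in L^1\cap L^2$. Let $(\eta,\xi)$ be the Fourier variables of $(x,v)$, and set $m:=|\xi-\sig\eta|$ at time $\sig$. Then $\cE(g,g)\approx\|m^s\hat g\|_2^2$. The energy identity and the equation give
\[
\int_0^t\|m^s\hat g\|_2^2\,\d\sig+\int_0^t\|m^{-s}\pl_\sig\hat g\|_2^2\,\d\sig\le\gm\|g_o\|_2^2 .
\]
Integrating $\pl_\sig|\hat g|^2$ in time for each frequency, we infer
\[
\int\sup_{\sig\in(0,t)}|\hat g|^2\,\d\eta\d\xi\le\gm\|g_o\|_2^2 .
\]
Let $\rho>0$. The set $\{m>\rho\}$ contributes at most $\gm\rho^{-2s}\|g_o\|_2^2$ to $\int_0^t\|\hat g\|_2^2\,\d\sig$. So does the set $\{m\le\rho,\ |\eta|>\rho^{1+2s}\}$, because a fixed frequency stays in it for a time at most $2\rho/|\eta|\le2\rho^{-2s}$. The remaining set has measure $\gm\rho^{2sD}$ at each time, and $|\hat g|\le\|g_o\|_1$. As $\|g\|_2$ is non-increasing,
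\[
t\|g(t)\|_2^2\le\gm\rho^{-2s}\|g_o\|_2^2+\gm t\rho^{2sD}\|g_o\|_1^2 .
\]
Apply this on $(t/2,t)$, with $\rho^{-2s}$ a small multiple of $t$, to get
\[
t^D\|g(t)\|_2^2\le\tfrac12(t/2)^D\|g(t/2)\|_2^2+\gm\|g_o\|_1^2 .
\]
Taking the supremum in $t$ yields $\|S(t,0)\|_{L^1\to L^2}\le\gm t^{-D/2}$. The same holds for the adjoint, and composing the two bounds completes the proof.
\end{proof}

By Lemma~\ref{Lm:Nash} and Proposition~\ref{Prop:IS}(i), the function $S(t,\tau)f(z)$ is locally H\"older continuous in $(t,z)$ for $t>\tau$, with a norm controlled by $\|f\|_1$. So $f\mapsto S(t,\tau)f(z)$ is represented by some $\Gamma(t,z;\tau,\cdot)\in L^1\cap L^\infty$. It equals $S(\sig,\tau)^*\Gamma(t,z;\sig,\cdot)$ for $\tau<\sig<t$. Thus it is a bounded solution of the backward equation, and is H\"older continuous in $(\tau,z')$ too. Consequently $\Gamma$ is jointly continuous. Exchanging the roles of the variables, $\Gamma(\cdot,\cdot\,;\tau,z')$ is a finite energy solution on compact subintervals of $(\tau,\infty)$. Since $P\le S$, the operator $P(t,\tau)$ has a measurable kernel $p$ with $0\le p\le\gm(t-\tau)^{-D}$.

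\subsection{Propagation of weights}
\begin{lemma}\label{Lm:initial}
There exists $t_o\in(0,\frac14)$ depending only on the data with the following property. If $g_o\in C_o^\infty(\rz)$ takes values in $[0,1]$ and is constant in $K_8(z_o)$, then
\[
|S(t,\tau)g_o(z_o)-g_o(z_o)|\le\tfrac14\qquad\text{whenever }0<t-\tau\le t_o .
\]
The same holds for $S(t,\tau)^*$.
\end{lemma}
\begin{proof}
Return to the original variables. By invariance, we may assume that $\tau=0$, that $z_o=0$, and that $g_o$ is constant in $K_4$. Extend the solution $g$ to $t\in[-\frac34,0)$ by $g_o(x-tv,v)$. For these times $Yg=0$, and $g$ is constant where $|x|<1$ and $|v|<\frac32$. Hence $|\cL g|\le\gm$ there for $|v|<1$. Proposition~\ref{Prop:IS}(i) on the interval $(-\frac34,\frac14]$ gives $|g(t,0)-g_o(0)|\le\gm t^\alpha$ for $0<t\le\frac14$.
\end{proof}

Let $\cW$ be the class of functions $\phi:\rz\to[0,\infty]$ such that
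\[
\phi(z+z')\le(1+2|z'|)^{2\be+1}\phi(z)\qquad\text{for all }z,z'.
\]
It is closed under sums, translations, and convolution with non-negative measures. It contains
\[
\om_t(z):=\br{z}^{-\be}\br{x+tv}^{-\be}\quad\text{for }t\in[0,1],\qquad\text{and}\qquad\Phi:=\int_0^1\om_t\,\d t .
\]
Note that $\Phi$ is even and integrable, and that $\br{z}^{-2\be}\le\gm\Phi(z)$.

\begin{lemma}\label{Lm:weights}
There exists $A>1$ depending only on the data, such that for all $\phi\in\cW$ and $0\le\tau<t\le1$,
\[
P(t,\tau)\phi\le A\phi\qquad\text{and}\qquad S(t,\tau)\phi\ge A^{-1}\phi .
\]
The same holds for the adjoints. Moreover, for a.e.\ $(z,z')$,
\begin{equation}\label{Eq:p}
p(t,z;\tau,z')\le\gm(t-\tau)^{-D}\Phi(z-z').
\end{equation}
\end{lemma}
\begin{proof}
By composition, it suffices to prove the first two inequalities for $t-\tau\le t_o$. For the second, choose in Lemma~\ref{Lm:initial} a function $g_o$ that equals $1$ in $K_8(z_o)$ and is supported in $K_9(z_o)$. Then $\phi\ge\gm^{-1}\phi(z_o)g_o$, and so $S\phi(z_o)\ge\gm^{-1}\phi(z_o)$.

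For the first, we adapt the usual iteration of exit times. Let $f=P(\cdot,\tau)f_o$, where $f_o\in L^2$, $0\le f_o\le1$, and $f_o=0$ in $K_R$. Let $m(r)$ be the essential supremum of $f$ on $[\tau,t]\times K_r$. We claim that
\begin{equation}\label{Eq:third}
m(r-23)\le\tfrac13m(r)\qquad\text{for }23<r\le R .
\end{equation}
Take a smooth $g_o$ with values in $[0,1]$, equal to $1$ in $K_{r-15}$ and supported in $K_{r-14}$, and let $g=S(\cdot,\tau)g_o$. By Lemma~\ref{Lm:initial}, $g\ge\frac34$ in $K_{r-23}$ and $g\le\frac14$ outside $K_{r-6}$. Consider
\[
\tilde f:=f-\tfrac43m(r)(1-g).
\]
It is non-positive in $K_r\setminus K_{r-6}$ at all times, and in $K_r$ at time $\tau$. It satisfies
\[
\pl_t\tilde f+\cL_o\tilde f=-\kappa\tilde f-\tfrac43m(r)J(1-g)\le-\kappa\tilde f .
\]
Use \eqref{Eq:energy} with $q=2$ and a function $\z$ that equals $1$ in $K_{r-4}$ and is supported in $K_{r-2}$. The term with $\nabla\z$ vanishes, and the source term is non-positive. Hence $\tilde f\le0$ in $K_{r-4}$, and \eqref{Eq:third} follows.

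Iterating \eqref{Eq:third} and using translation invariance, we obtain for a.e.\ $z$
\[
\int_{|z'-z|>R}p(t,z;\tau,z')\,\d z'\le\gm\,3^{-R/23}\qquad\text{for all }R>0 .
\]
Thus $\int p\,(1+2|z-z'|)^{2\be+1}\d z'\le\gm$, which gives $P\phi\le\gm\phi$.

Finally, write $p(t,z;\tau,z')=\int p(t,z;\sig,z'')p(\sig,z'';\tau,z')\,\d z''$ with $\sig=\frac12(t+\tau)$, and use
\[
\br{z-z'}^{2\be}\le\gm\br{z-z''}^{2\be}+\gm\br{z''-z'}^{2\be}.
\]
In each of the two resulting integrals, bound one kernel by $\gm(t-\tau)^{-D}$. What is left is a moment of order $2\be$ of $P$ or of $P^*$, which is at most $\gm$ by the first part. This proves \eqref{Eq:p}.
\end{proof}

\subsection{A lower bound near the diagonal}
\begin{lemma}\label{Lm:near}
There exists $r_1>0$ depending only on the data, such that $\Gamma(t,z;\tau,z')\ge\gm^{-1}$ whenever $\frac14\le t-\tau\le1$ and $|z-z'|<r_1$.
\end{lemma}
\begin{proof}
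Let $g=\Gamma(\cdot,\cdot\,;0,0)$ in the original variables. Lemma~\ref{Lm:initial} for $S^*$ gives $\int_{K_{18}}g(t,z)\,\d z\ge\frac34$ for $t\le t_o$, whatever the coefficient. By dilation, with $B$ as in Proposition~\ref{Prop:IS},
\[
\int_Bg(t,z)\,\d z\ge\tfrac34\qquad\text{for }0<t\le t_1:=t_o(r_o/18)^{2s}.
\]
For $t\ge t_1/2$ we have $g\le\gm$ by Lemma~\ref{Lm:Nash}. Therefore $\int_{t_1/2}^{t_1}\int_Bg^\varep\ge\gm^{-1}$. Proposition~\ref{Prop:IS}(ii) on the interval $[t_1/2,1+t_1/2]$ yields $g(1,\cdot)\ge\gm^{-1}$ in $B$. The lemma follows by invariance.
\end{proof}

\subsection{A convolution inequality}
\begin{lemma}\label{Lm:conv}
The measure $\nu:=\int_0^1\nu_t\,\d t$ satisfies $\nu*\Phi\le\gm\Phi$.
\end{lemma}
\begin{proof}
For $y\in\rn$ and $|\theta|\le1$ we have
\begin{equation}\label{Eq:elem}
\int_{\rn}\br{y+\theta h}^{-\be}\br{h}^{-\be}\,\d h\le\gm\br{y}^{-\be}.
\end{equation}
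Indeed, we may assume $|y|>1$. Where $|\theta h|\le|y|/2$, the first factor is at most $\gm\br{y}^{-\be}$. Elsewhere the second factor is at most $(2|\theta|/|y|)^\be$, while the first has integral $\gm|\theta|^{-N}$, and $\be>N$.

Now
\[
\nu*\Phi(z)=\int_0^1\!\!\int_0^1\!\!\int_{\rn}\br{h}^{-\be}\br{z+\ell_th}^{-\be}\br{x+\sig v+(\sig-t)h}^{-\be}\,\d h\d\sig\d t .
\]
Where $|h|\le|z|/4$, the middle factor is at most $\gm\br{z}^{-\be}$, and \eqref{Eq:elem} bounds the inner integral by $\gm\om_\sig(z)$. Where $|h|>|z|/4$, the first factor is at most $\gm\br{z}^{-\be}$. With $w=v+h$, the product of the other two is at most $\br{w}^{-\be}\br{x+tv+(\sig-t)w}^{-\be}$. So \eqref{Eq:elem} bounds this part by $\gm\om_t(z)$. Integrate in $\sig$ and $t$ to conclude.
\end{proof}

\section{Proof of Theorem~\ref{Thm:kernel}}\label{S:kernel}
By invariance, it is enough to treat $\tau=0$ and $t=1$. In the moving frame, the assertion then becomes
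\[
\Gamma(1,z;0,z')\approx\Phi(z-z').
\]
For a positive operator $B$ and an even $\phi\in\cW$, write $B\preceq\phi$ if $Bf\le\phi*f$ for all $f\ge0$, and $B\succeq\phi$ for the opposite inequality. Both relations pass to the adjoint. Since $\phi*f\in\cW$, Lemma~\ref{Lm:weights} gives the following rules, in which the times are arbitrary:
\begin{align}
B\preceq\phi\quad&\Longrightarrow\quad PB,\ BP\preceq A\phi\quad\text{and}\quad J_tB,\ BJ_t\preceq\gm\,\nu_t*\phi;\label{Eq:rule1}\\
B\succeq\phi\quad&\Longrightarrow\quad S'B,\ BS'\succeq\gm^{-1}\phi .\label{Eq:rule2}
\end{align}
The rules for multiplication on the right follow from those on the left by taking adjoints.

\subsection{The upper bound}
Fix $0<t_1<\dots<t_n<1$ and consider the integrand of $S_n(1,0)$ in \eqref{Eq:Dyson}. One of its $n+1$ factors $P$ acts over an interval of length at least $1/(n+1)$. By \eqref{Eq:p}, this factor is $\preceq\gm(n+1)^D\Phi$. Attach the remaining factors one at a time, on the left and on the right, using \eqref{Eq:rule1}. The integrand is then
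\[
\preceq\gm^{n+1}(n+1)^D\,\nu_{t_1}*\dots*\nu_{t_n}*\Phi .
\]
This expression is symmetric in $t_1,\dots,t_n$. Integrating over the simplex and applying Lemma~\ref{Lm:conv} $n$ times, we obtain
\[
S_n(1,0)\preceq\frac{\gm^{n+1}(n+1)^D}{n!}\,\nu^{*n}*\Phi\le\frac{\gm^{n+1}}{n!}\Phi .
\]
Summation gives $S(1,0)\preceq\gm\Phi$.

If we apply the integrand of \eqref{Eq:Dyson} directly to a weight, no smoothing is needed. For later use we record the result: for $\phi\in\cW$ and $0<t\le1$,
\begin{equation}\label{Eq:Sphi}
S(t,0)^*\phi\le A\sum_{n\ge0}\frac{\gm^n}{n!}\,\nu^{*n}*\phi .
\end{equation}

\subsection{The lower bound}
Let $t_2-t_1\ge\frac14$. The map $(h_1,h_2)\mapsto z=\ell_{t_1}h_1+\ell_{t_2}h_2$ has Jacobian $(t_2-t_1)^N$ in absolute value, and
\[
x+t_1v=(t_1-t_2)h_2,\qquad x+t_2v=(t_2-t_1)h_1 .
\]
Hence $\nu_{t_1}*\nu_{t_2}$ has a density that is at least $\gm^{-1}\phi_{t_1,t_2}$, where
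\[
\phi_{t_1,t_2}(z):=\br{x+t_1v}^{-\be}\br{x+t_2v}^{-\be}\in\cW .
\]
By Lemma~\ref{Lm:near} for $\cL'$, we have $S'(t_2,t_1)f\ge\gm^{-1}\chi_{K_{r_1}}*f$ for $f\ge0$. Therefore
\[
M_{t_2}S'(t_2,t_1)M_{t_1}\succeq\gm^{-1}\phi_{t_1,t_2}.
\]
By \eqref{Eq:rule2}, the whole integrand of \eqref{Eq:two} satisfies the same relation. Finally, $\phi_{t_1,t_2}$ is symmetric in $t_1,t_2$ and is at least $\gm^{-1}\om_{t_1}$. Thus
\[
\int_{t_2-t_1\ge\frac14}\phi_{t_1,t_2}\,\d t_1\d t_2=\frac12\int_{|t_2-t_1|\ge\frac14}\phi_{t_1,t_2}\,\d t_1\d t_2\ge\gm^{-1}\Phi ,
\]
and $S(1,0)\succeq\gm^{-1}\Phi$. Since $\Gamma$ is continuous, both bounds hold everywhere. \qed

\medskip
We note a consequence in the original variables, with $\om_\sig$ defined by the same formula for all $\sig\ge0$. If $z$ ranges over a bounded set and $t-\tau$ over a compact subset of $(0,\infty)$, then
\begin{equation}\label{Eq:mono}
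C^{-1}\int_0^{t-\tau}\om_\sig(z')\,\d\sig\le\Gamma(t,z;\tau,z')\le C\int_0^{t-\tau}\om_\sig(z')\,\d\sig\qquad\text{for all }z'\in\rz,
\end{equation}
where $C$ depends only on the data and on the two sets. This can be read off from the formula for $G$. The integral is independent of $z$ and increasing in $t$.

\section{Representation of non-negative solutions}\label{S:rep}

\begin{proposition}\label{Prop:rep}
Let $u\ge0$ be a global weak solution to \eqref{Eq:1}. Then $u$ has a continuous representative, and in the original variables
\[
u(t,z)=\int_{\rz}\Gamma(t,z;\tau,z')u(\tau,z')\,\d z'\qquad\text{for all }\tau<t\text{ in }I .
\]
\end{proposition}
\begin{proof}
As $I$ is open, by invariance we may assume that $\tau=0$ and $[0,1]\subset I$, and consider only $t\le t_1$ for a fixed $t_1<1$. We use the moving frame. The constants $C$ below may depend on $u$ and $t_1$.

\smallskip
\emph{Step 1: growth in $L^q$.} For $z_o\in\rz$ and $\lambda>0$, let
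\[
\Sigma:=\{u>\lambda\}\cap\big((0,t_1)\times K_1(z_o)\big),\qquad g(t):=\int_0^tS(t,\sig)\chi_\Sigma(\sig)\,\d\sig ,
\]
and suppose $|\Sigma|>0$. Use the contraction in $L^\infty$ for $t-\sig<\delta$, and Lemma~\ref{Lm:Nash} otherwise. This gives $g\le\delta+\gm\delta^{-D}|\Sigma|$ for every $\delta>0$. Hence
\[
g\le g_*:=\gm|\Sigma|^{\frac1{D+1}} .
\]
Where $\lambda g/g_*>u$ we have $u<\lambda$, so the source $\chi_\Sigma$ of $g$ vanishes there. Lemma~\ref{Lm:comp} yields $\lambda g/g_*\le u$. On the other hand, Theorem~\ref{Thm:kernel} gives $g(1,\cdot)\ge C^{-1}\br{z_o}^{-2\be}|\Sigma|$ in $K_1$. Since $u(1,\cdot)$ is integrable over $K_1$, we conclude that
\[
|\Sigma|\le C\big(\br{z_o}^{2\be}/\lambda\big)^{1+\frac1D}.
\]
Set $q:=1+\frac1{2D}\in(1,2)$. Integrating in $\lambda$ and covering $K_R$ with unit balls, we obtain
\begin{equation}\label{Eq:growth}
\int_0^{t_1}\!\!\int_{K_R}u^q\,\d z\d t\le CR^{2\be q+2N}\qquad\text{for }R\ge1 .
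\end{equation}

\emph{Step 2: Duhamel's formula for the short range part.} We claim that for $t\le t_1$,
\begin{equation}\label{Eq:Duh}
u(t)=P(t,0)u(0)+\int_0^tP(t,\sig)J_\sig u(\sig)\,\d\sig .
\end{equation}
By \eqref{Eq:split1}, $\pl_tu+(\cL_o+\kappa)u=Ju$. Proposition~\ref{Prop:energy} shows that $(1+u)Ju\in L^1_{\loc}$. Let $g_n$ solve \eqref{Eq:Cauchy} with $\mathcal A=\cL_o+\kappa$, with the datum $u(0)\chi_{K_n}$, and with the source $H_n:=\min\{Ju,n\}\chi_{K_n}$. By Lemma~\ref{Lm:comp}, $0\le g_n\le u$. Moreover $g_n$ increases to the right-hand side of \eqref{Eq:Duh}, which we call $g$.

Apply \eqref{Eq:energy} to $f_n:=u-g_n\ge0$, with $\z=1$ in $K_R$ and $\z$ supported in $K_{R+1}$. The source is $Ju-H_n-\kappa f_n$, so the last term in \eqref{Eq:energy} is at most
\[
q\int_0^t\!\!\int(Ju-H_n)(1+u)\z^2\,\d z\d\sig .
\]
This tends to zero as $n\to\infty$, and so does the initial term. Therefore $f:=u-g$ satisfies
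\[
\int_{K_R}f^q(t)\,\d z\le\gm\int_0^t\!\!\int_{K_{R+3}}f^q\,\d z\d\sig\qquad\text{for all }R\ge1 .
\]
Iterating $j$ times and using $0\le f\le u$ and \eqref{Eq:growth}, we find
\[
\int_{K_R}f^q(t)\,\d z\le\frac{\gm^j}{(j-1)!}\,C(R+3j)^{2\be q+2N}\longrightarrow0 .
\]
This proves \eqref{Eq:Duh}.

\smallskip
\emph{Step 3: summation of the long jumps.} Insert \eqref{Eq:Duh} into itself repeatedly. All terms are non-negative, and we get
\[
u(t)=\sum_{n\le j}S_n(t,0)u(0)+R_j(t),\qquad R_j(t):=\int_0^tS_j(t,\sig)J_\sig u(\sig)\,\d\sig .
\]
By \eqref{Eq:split2}, the function $e^{c_*t}u$ solves the equation for $\cL'$ with the source $e^{c_*t}Mu\ge0$. Lemma~\ref{Lm:comp} with truncated sources and monotone convergence give
\[
\int_0^tS'(t,\sig)M_\sig u(\sig)\,\d\sig\le e^{c_*}u(t).
\]
Theorem~\ref{Thm:kernel} applies to both $\cL$ and $\cL'$, so $S\le\gm S'$. Also $J\le\gm M$. Consequently
\[
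\sum_{j\ge0}R_j(t)=\int_0^tS(t,\sig)J_\sig u(\sig)\,\d\sig\le\gm\,u(t)<\infty\quad\text{a.e.}
\]
Thus $R_j(t)\to0$ a.e., and $u(t)=S(t,0)u(0)$ a.e.

In particular, the integral in the statement is finite for a.e.\ $z$ at every time in $I$ later than $\tau$. By \eqref{Eq:mono} and dominated convergence, it is finite everywhere and continuous in $(t,z)$.
\end{proof}

Applying the proposition to $u\equiv1$, for the forward and the backward equation, we find
\begin{equation}\label{Eq:mass}
\int\Gamma(t,z;\tau,z')\,\d z'=\int\Gamma(t,z;\tau,z')\,\d z=1 .
\end{equation}

\section{Harnack estimates and initial traces}\label{S:Harnack}

\subsection{Proof of Theorem~\ref{Thm:Harnack}}
By invariance, assume $\rho=1$ and $(t_o,z_o)=(0,0)$. Proposition~\ref{Prop:rep} with $\tau=-2$, together with \eqref{Eq:mono}, gives
\[
u(t,z)\approx\int_0^{t+2}\!\!\int_{\rz}u(-2,z')\,\om_\sig(z')\,\d z'\d\sig\qquad\text{for }(t,z)\in Q_1(0,0).
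\]
The right-hand side does not depend on $z$ and is non-decreasing in $t$. \qed

\subsection{Proof of Theorem~\ref{Thm:tail}}
As before, $u(1,z)\approx\int u(0)\Phi\,\d z'$ for $|z|\le1$. In the moving frame, the integral in the theorem is comparable to
\[
\int_0^1\!\!\int u(t)\,\om_t\,\d z\d t=\int u(0)\Big(\int_0^1S(t,0)^*\om_t\,\d t\Big)\d z .
\]
By Lemma~\ref{Lm:weights}, the inner integral is at least $A^{-1}\Phi$. By \eqref{Eq:Sphi} and Lemma~\ref{Lm:conv}, it is at most $A\sum_n\frac{\gm^n}{n!}\nu^{*n}*\Phi\le\gm\Phi$. \qed

\subsection{Proof of Theorem~\ref{Thm:trace}}
Let $u\ge0$ be a global solution. By Proposition~\ref{Prop:rep} and \eqref{Eq:mono}, $u(\tau,\cdot)$ is bounded in $L^1_{\loc}$ as $\tau\downarrow0$. So it converges vaguely to a Radon measure $\mu$ along some sequence $\tau_j\downarrow0$.

To prove \eqref{Eq:Widder} at a given time, dilate so that this time is $1<T$, and use the moving frame. Theorem~\ref{Thm:tail}, rescaled to $[\tau,1]$ with $\tau\downarrow0$, shows that $\int_0^1\int u\,\om_\sig\,\d z\d\sig<\infty$. Let $\vartheta_R:=\min\{1,\br{\,\cdot\,}/R\}$. Then $\om_\sig\vartheta_R\in\cW$, and Lemma~\ref{Lm:weights} with Proposition~\ref{Prop:rep} gives
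\[
\int u(\tau)\,\om_\sig\vartheta_R\,\d z'\le A\int u(\sig)\,\om_\sig\vartheta_R\,\d z'\qquad\text{for }\tau<\sig<1 .
\]
For fixed $z$ and $\tau\le\frac12$, the upper bound in \eqref{Eq:mono} reads $\Gamma(1,z;\tau,\cdot)\le C\int_\tau^1\om_\sig\,\d\sig$ in this frame. Hence
\[
\int_{|z'|>R}\Gamma(1,z;\tau,z')u(\tau,z')\,\d z'\le C\int_0^1\!\!\int u\,\om_\sig\vartheta_R\,\d z'\d\sig .
\]
The right-hand side is independent of $\tau$ and tends to zero as $R\to\infty$. Since $\Gamma$ is continuous, we may let $\tau=\tau_j\to0$ in Proposition~\ref{Prop:rep} and obtain \eqref{Eq:Widder}. Then \eqref{Eq:adm} follows from \eqref{Eq:mono}.

Conversely, let $\mu$ satisfy \eqref{Eq:adm} and define $u$ by \eqref{Eq:Widder}. By \eqref{Eq:mono}, $u$ is finite and continuous. It is the increasing limit of the functions $u_n$ generated by $\mu|_{K_n}$, which are finite energy solutions for positive times. Theorem~\ref{Thm:tail}, rescaled and applied to $u_n$, shows that $\int u\br{v}^{-\be}\d v$ is locally integrable in $(t,x)$. Thus $Ju\in L^1_{\loc}$. As $u$ is locally bounded, Proposition~\ref{Prop:energy} with $q=2$ bounds the local energies of $u_n$ uniformly. Passing to the limit, we see that $u$ is a global weak solution.

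It remains to recover $\mu$ from $u$. Assume $T>1$ by dilation, so that $\int\Phi\,\d\mu<\infty$. For $\vp\in C^\infty_o(\rz)$ we have, in the moving frame,
\[
\int u(t)\vp\,\d z=\int S(t,0)^*\vp\,\d\mu .
\]
By \eqref{Eq:mass} and Theorem~\ref{Thm:kernel}, $S(t,0)^*\vp\to\vp$ pointwise as $t\downarrow0$. Since $|\vp|\le C\Phi$, \eqref{Eq:Sphi} and Lemma~\ref{Lm:conv} give $|S(t,0)^*\vp|\le C\Phi$. By dominated convergence $u(t)\to\mu$, and the same then holds in the original variables. In particular $\mu$ is unique. \qed

\subsection{Proof of Corollary~\ref{Cor:Liouville}}
We may assume that $\inf u=0$. Theorem~\ref{Thm:Harnack} with $\rho\to\infty$ gives $\sup u(\tau,\cdot)\le\gm\inf u(\tau,\cdot)$ for every $\tau$. By Proposition~\ref{Prop:rep} and \eqref{Eq:mass}, the supremum is non-increasing in $\tau$ and the infimum is non-decreasing. So the infimum tends to $0$ as $\tau\to-\infty$, and $u\equiv0$. \qed

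\subsection{Further discussion}
We use the original variables and fix a unit vector $e\in\rn$.

\begin{proof}[Proof of Proposition~\ref{Prop:sharp}]
(i) Let $u=\Gamma(\cdot,\cdot\,;-3,z')$ with $z'=(-\frac52Re,Re)$ and $R$ large. This describes a fast particle that passes the origin at time $-\frac12$. By \eqref{Eq:mono},
\[
u(0,0)\approx R^{-\be-1},\qquad u(-\tfrac34,0)\approx R^{-2\be}.
\]
Since $\be>1$, the quotient tends to infinity with $R$.

(ii) Let $\theta>0$ be small, and place the pole at time $-\theta$ and at a point $z'\notin\overline\Omega$. In the following comparisons the constants may depend on $t_*$. If $\Omega=\rn\times\{|v|<1\}$, take $z'=(0,2e)$. Theorem~\ref{Thm:kernel} gives
\[
\Gamma(0,0;-\theta,z')\approx\theta^{-D+\frac{\be+1}{2s}},\qquad\Gamma(t_*,0;-\theta,z')\approx1 .
\]
If $\Omega=\{|x|<1\}\times\rn$, take $z'=(-2e,2e/\theta)$. Then
\[
\Gamma(0,0;-\theta,z')\approx\theta^{-D+(\be+1)(1+\frac1{2s})},\qquad\Gamma(t_*,0;-\theta,z')\approx\theta^{\be+1}.
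\]
In both cases the quotient is of order $\theta^{-(N-1)(1+\frac1{2s})}$, which is unbounded for $N\ge2$.

Now replace the pole by a smooth non-negative bump, supported outside $\overline\Omega$ and so close to $z'$ that the quotient changes by at most a factor $2$. Extend the resulting solution by zero to $t<-\theta$. It is bounded, and it is a weak solution in $\rr\times\Omega$ because its datum vanishes in $\Omega$.
\end{proof}

The obstruction in (i) disappears on the torus. Suppose that $u\ge0$ is a global solution which is $1$-periodic in each $x_i$, and that $[0,1]\subset I$. For $\sig\in[0,1]$ we have
\[
\sum_{n\in\mathbb Z^N}\om_\sig(x+n,v)\approx\int_{\rn}\om_\sig(y,v)\,\d y\approx\br{v}^{-\be}.
\]
Proposition~\ref{Prop:rep} and \eqref{Eq:mono} then give
\[
u(t,x,v)\approx\int_{[0,1]^N}\int_{\rn}\frac{u(0,x',v')}{\br{v'}^{N+2s}}\,\d v'\d x'\qquad\text{for }t\in[\tfrac12,1],\ x\in\rn,\ |v|\le1 .
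\]
At the scale of the period, the order of the times therefore plays no role, just as in the drift-free theory of \cite{LW}.

\end{document}
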